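\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\pad}{\mathfrak{p}}
\newcommand{\ent}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{conjecture}{\sc Conjecture}
\newtheorem{question}{\sc Question}
\newtheorem{problem}{\sc Problem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Cohomology free systems on simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

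\begin{abstract}
We construct a smooth cohomology free flow on every product of sufficiently
many three-spheres. Thus the conjectures of Katok and of Greenfield and Wallach
fail even on simply connected manifolds, and a cohomology free flow need not
have any quasi-periodic factor.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth (that is, $C^\infty$) vector field on a closed connected
manifold $M$. It is \emph{cohomology free} if for each smooth function $f$ the
equation
$$
Xu=f-c
$$
has a smooth solution $u$ for some constant $c$. For a diffeomorphism $F$ one
replaces $Xu$ by $u\circ F-u$. A cohomology free vector field preserves a
smooth volume, and its flow is minimal and uniquely ergodic \cite{Ka}. It is
also \emph{globally hypoelliptic}: a distribution $u$ is smooth whenever $Xu$
is. In fact the two properties are equivalent \cite{Fo}.

The classical examples are the constant vector fields $\alpha$ on $\T^d$ which
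are diophantine, meaning that $|k\cdot\alpha|\ge c|k|^{-\gamma}$ for some
$c,\gamma>0$ and all nonzero $k\in\Z^d$. Greenfield and Wallach \cite{GW}, in
terms of hypoellipticity, and Katok \cite{Hu,Ka} proposed that there are no
others.

\begin{conjecture}\label{conj}
Up to smooth conjugacy, the only cohomology free vector fields are the
diophantine constant vector fields on tori.
\end{conjecture}

The basic general result is due to F. and J. Rodriguez Hertz \cite{RR}: a
cohomology free flow fibers over a diophantine flow on $\T^{\beta_1}$, with
$\beta_1$ the first Betti number of $M$. This locates the quasi-periodic part of
the flow, but leaves open whether there has to be one. Our main theorem shows
that it can be absent altogether.

\begin{theorem}\label{main}
For every sufficiently large $m$, the simply connected manifold $(S^3)^m$
carries a smooth cohomology free vector field. It preserves Haar measure, and
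its time-one map is a cohomology free diffeomorphism.
\end{theorem}

\begin{cor}\label{coro}
Conjecture \ref{conj} and its analogue for diffeomorphisms fail on simply
connected manifolds. There are cohomology free flows which are topologically
weakly mixing, and so have no nontrivial equicontinuous factor. There are also
cohomology free flows for which the fibers of the fibration of \cite{RR} are not
simply connected.
\end{cor}

The last statement answers Problem 2 of \cite{RR} in the negative.

The theorem rests on the fact that it is enough to solve the cohomological
equation approximately. Fix an integer $R\ge3$, put $N_n=2^{R^n}$, and let
$\|\cdot\|_s$ be the $C^s$ norm. A sequence $(f_n)$ of smooth functions is
\emph{moderate} if for some $a$ we have $\|f_n\|_s=O(N_n^{a(s+1)})$ for every
$s$. It is \emph{negligible} if $\|f_n\|_s=O(N_n^{-a})$ for all $s$ and $a$.

\begin{prop}\label{criterion}
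Let $X$ preserve a smooth volume. Suppose that for every moderate sequence
$(f_n)$ of functions with zero average there is a moderate sequence $(u_n)$ such
that $(Xu_n-f_n)$ is negligible. Then $X$ is cohomology free.
\end{prop}

Conjecture \ref{conj} is true on surfaces \cite{GW}, in dimension three
\cite{Fo,Ko,Ma}, and for homogeneous flows \cite{FFR}. The closest construction
to ours is that of Avila, Fayad and Kocsard \cite{AFK}. Using the method of
Anosov and Katok \cite{AK}, they found skew products over circle rotations, on
manifolds other than tori, whose coboundaries are dense among the functions of
zero average. Karaliolios \cite{Kar} explained why constructions of that kind do
not give cohomology free systems.

From \cite{AK,AFK} we take the use of successive conjugations by equidistributed
maps into a compact group. Here, however, the approximating flows are not
conjugates of translations: each of them simulates the next one. The idea of
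such a hierarchy comes from self-simulating cellular automata and tilings
\cite{Ga,DRS}. Computing by commutators, with auxiliary variables of unknown
value, is an idea of Ben-Or and Cleve \cite{BC}, and concealing a computation by
random left and right multiplications appears in Kilian \cite{Ki}. Commutators
are used to prescribe return maps in \cite{BGH}. The language of moderate and
negligible sequences is Colombeau's \cite{Co}. No result of these papers is
needed below.

Some open questions are collected in the last section.

\section{Proof of proposition \ref{criterion}}

We use the same terms for vector fields, and for maps between compact
submanifolds of Euclidean spaces. Both classes are stable under the shifts
$n\mapsto n\pm1$, under multiplication by moderate functions, and under right
composition with moderate maps. The inverses of a moderate sequence of volume
preserving diffeomorphisms are moderate. By Sobolev embedding and the inequality
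$\|g\|_{H^s}^2\le\|g\|_{L^2}\|g\|_{H^{2s}}$, a moderate sequence whose $L^2$
norms are $O(N_n^{-a})$ for all $a$ is negligible.

\begin{proof}[Proof of proposition \ref{criterion}]
Let $f$ have zero average. The hypothesis, applied to the constant sequence,
gives a moderate $(u_n)$ with $Xu_n-f$ negligible. We may take $u_n$ of zero
average. Then $w_n=u_{n+1}-u_n$ is moderate and $Xw_n$ is negligible. Apply the
hypothesis again, to get a moderate $(v_n)$ with $r_n=w_n-Xv_n$ negligible. Since
$$
\|w_n\|_{L^2}^2=-\langle Xw_n,v_n\rangle+\langle w_n,r_n\rangle ,
$$
the sequence $(w_n)$ is negligible. Hence $u_n$ converges in $C^\infty$, and the
limit solves $Xu=f$.
\end{proof}

\section{Proof of theorem \ref{main}}

We shall build vector fields $X_n$ and volume preserving diffeomorphisms $H_n$
such that $(H_n)_*X_{n+1}-X_n$ is negligible. Each $X_n$ is a fixed translation
field, modified inside finitely many long flow boxes. While crossing a box, its
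flow performs a sequence of elementary moves whose net effect is to advance
$X_{n+1}$ a little. The map $H_n$ multiplies half of the factors of $(S^3)^m$ by
rapidly varying functions with exactly uniform distribution, which we call pads.
This makes averages over that half disappear. The moves must be performed
without ever leaving one of these factors with no pad, and this is possible
because left and right multiplications commute. The next map $H_{n+1}$ takes
care of the other half.

\subsection{Conventions}

Let $G=S^3$ be the group of unit quaternions, and $\g$ its Lie algebra, with
basis $\qi,\qj,\qk$. Put $\CC=\R+\R\qi$ and $e(x)=e^{2\pi\qi x}$, coordinatewise
if $x$ is a vector. Let $M=G^m$, with $10d\le m<10d+10$. Group $10d$ of the
factors into ten \emph{blocks} $G^d$, and call the others \emph{spare}. Divide
$M$ into two halves of five blocks each, the spare factors going into one of
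them. At level $n$ one half is called \emph{public} and the other
\emph{private}. At level $n+1$ the roles are exchanged.

Objects of level $n$ need only be defined for large $n$. We usually omit the
index $n$, and a prime marks an object of level $n+1$. An object is \emph{fixed}
if it depends at most on the parity of $n$. The letter $C$ denotes absolute
constants, independent of $R$ and $d$, while the terms $O(\cdot)$ and $o(1)$ may
depend on $R$ and $d$. We shall meet finitely many conditions of the form
$$
R\ge C,\qquad d\ge CR,
$$
and we choose first $R$ and then $d$ so as to satisfy them.

A map $g=g_n$ has \emph{frequency} $L=L_n$ if $\|g\|_s=O(L^s)$ for each $s\ge0$.
It is \emph{regular of order $a$} if $\|g\|_s\le N^{-a+o(1)}$ for each $s$, and
\emph{regular} if this holds with $a=0$. Negligible maps are regular of every
order. Estimates for families are understood to be uniform. A product of
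$N^{o(1)}$ regular $G$-valued maps is regular. Several times we let a parameter
tend to a limit \emph{slowly} with $n$. This refers to the usual diagonal choice,
which retains countably many estimates, each valid for large $n$.

\subsection{Clocks and boxes}

The torus $\T^d$ acts on $M$: to get $z\cdot x$, multiply the $l$-th factor of
each block on the right by $e(x_l)$. Let
$$
\alpha=\delta\,(1,2^{1/d},\dots,2^{(d-1)/d}),
$$
with a small fixed $\delta>0$. We also write $\alpha$ for the corresponding
vector field on $M$. Taking norms in $\mathbb Q(2^{1/d})$ gives
\begin{equation}\label{dioph}
|k\cdot\alpha|\ge\mathrm{const}\,|k|^{1-d}\qquad(k\in\Z^d\setminus\{0\}).
\end{equation}
By this and the pigeonhole principle there is a positive
$\lambda_n\in\Z[2^{1/d}]$, with coefficients of size at most $N_n$, such that
$\lambda_n\asymp N_n^{1-d}$. Multiplication by $\lambda_n$ gives an integer
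matrix $A_n$, with entries of size at most $2N_n$, such that
$A_n\alpha=\lambda_n\alpha$. Put $B_n=A_{n-1}\cdots A_1$ and
$\epsilon_n=\lambda_{n-1}\cdots\lambda_1$. Then
$$
B\alpha=\epsilon\alpha,\qquad B'=AB,\qquad\epsilon'=\lambda\epsilon,\qquad
\|B'\|\le N^2,\qquad\epsilon\ge N^{-d}.
$$

View the quaternions as a right vector space over $\CC$. Choose pairwise
non-proportional linear forms $\ell_1,\dots,\ell_{20d}$ on it, so large that at
each point of $G$ at most one has modulus less than $4$. For $\bz\in G^d$ let
$|\bz|_c=\min_l|\ell_c(z_l)|$. Then $|\bz|_c\ge4$ for at least $19d$ indices $c$.
Where $|\bz|_c>0$, define $x^c(\bz)\in\T^d$ by
$e(x^c_l)=\ell_c(z_l)/|\ell_c(z_l)|$, so that $x^c(\bz\cdot x)=x^c(\bz)+x$.

Take smooth $\T^d$-invariant functions $\gamma_c,\tilde\gamma_c:G^d\to[0,1]$.
The first is $0$ for $|\bz|_c\le3$ and $1$ for $|\bz|_c\ge4$. The second is $0$
for $|\bz|_c\le1$ and $1$ for $|\bz|_c\ge2$. Let $b:\R\to[0,1]$ be smooth,
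supported in $(-1,2)$ and equal to $1$ near $[0,1]$. Put
$$
\rho_c=\gamma_c\Big(\sum_a\gamma_a^2\Big)^{-1/2},\qquad
\sigma_{kc}=\tilde\gamma_c\,b(\gamma_1+\dots+\gamma_c-3k)\quad(1\le k\le6d).
$$
Given a point and $k$, let $c(k)$ be the first $c$ with
$\gamma_1+\dots+\gamma_c\ge3k$ at that point. In a neighborhood of the point,
\begin{equation}\label{greedy}
\sigma_{k,c(k)}=1,\qquad \sigma_{l,c(k)}=0\quad\text{for }l\ne k .
\end{equation}

Let $\bz_1,\dots,\bz_5$ be the public blocks, and $\Sigma$ the unit sphere of
$\CC^{20d}$. The three \emph{clocks} of level $n$ are the maps
$$
\zeta^p:M\to\Sigma,\qquad
\zeta^p(z)=\Big(\rho_c(\bz_p)\,e\big((Bx^c(\bz_p))_p\big)\Big)_c\qquad(p=1,2,3).
$$
They satisfy $\zeta^p(z\cdot x)=e((Bx)_p)\,\zeta^p(z)$.

A \emph{type} is a factor $\tau$ of $M$ together with a side, left or right. We
denote it also by $\tau$. To each type assign two \emph{clock blocks}
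$\bz_{p},\bz_{\bar p}$, with $p<\bar p\le3$, which do not contain $\tau$. Take
$\bz_1,\bz_2$ when $\tau$ is private. The corresponding two clocks send the flow
of $\alpha$ to the flow
$$
\varphi_t(\zeta,\bar\zeta)=\big(e(t\alpha_p)\zeta,\,e(t\alpha_{\bar p})\bar\zeta\big)
$$
on $\Sigma^2$, run at speed $\epsilon$. A \emph{box} of this type is a set
$\{\varphi_t(q):q\in D,\ 0<t<1\}$, with $D$ an open transversal, such that
$(t,q)$ extend to coordinates near its closure. We also require one coordinate
$\zeta^p_c$ not to vanish on this closure. Boxes and functions on $\Sigma^2$ are
pulled back to $\Sigma^3$ and to $M$ without change of notation.

\begin{lemma}\label{boxes}
If $\delta$ is small, there are finitely many fixed boxes of each type, with all
closures pairwise disjoint in $\Sigma^3$, and fixed smooth functions
$\chi_\tau,w_\tau$ on $\Sigma^2$, such that $\chi_\tau$ is compactly supported in
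the parts $\frac13<t<\frac23$ of the boxes of type $\tau$, and
\begin{equation}\label{lag}
\tfrac{d}{dt}\big|_{t=0}\,w_\tau\circ\varphi_t=1-\chi_\tau .
\end{equation}
\end{lemma}

\begin{proof}
The function $\operatorname{Re}\sum_c(\zeta_c)^c$ is nonconstant on every Hopf
circle of $\Sigma$. So each circle crosses transversally a small disc in a level
set. Choose finitely many such discs whose interiors meet all circles, and slide
them along the circles to distinct levels. They are now disjoint. Give to each
type a different small translate of this family, and choose disjoint
neighborhoods $U_\tau$ of these translates. Let $U_\tau^0\Subset U_\tau$ be
smaller neighborhoods. The transversals of type $\tau$ are the products of the
interior of one of its discs with $U^0_\tau$. For small $\delta$ they give
disjoint boxes inside $U_\tau\times U_\tau$. Any two types have a clock in
common, so boxes of different types are disjoint too.

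The boxes of one type meet every orbit of $\T^2$ in $\Sigma^2$. Hence there is a
function with the required support and with positive average on each orbit.
Dividing it by this average gives $\chi_\tau$. Then \eqref{lag} is solved by
Fourier series on the orbits, using \eqref{dioph}.
\end{proof}

In a box of $M$, with $c$ the index attached to it, put
$$
x=x^c(\bz_p),\qquad \hat z=z\cdot(-x),\qquad\hat\theta=Bx-t\alpha\in\T^d .
$$
Along the flow of $\alpha$ the functions $q,\hat\theta,\hat z$ are constant and
$t$ has speed $\epsilon$. For any block $\bz$ and any index $a$,
\begin{equation}\label{static}
Bx^a(\bz)=\hat\theta+t\alpha+Bx^a(\hat\bz),\qquad
B'x^a(\bz)=A\hat\theta+\lambda t\alpha+B'x^a(\hat\bz).
\end{equation}
The value of a function \emph{at the entry}, or \emph{at the exit}, is its value
at the point with $t=0$, or $t=1$, of the same segment of $\alpha$-orbit.

\subsection{Pads}

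We shall use the following remark. If $Z$ is compact and $g:[0,1]\times Z\to G$
is smooth with $g(0,\cdot)=1$, then $g$ is a finite product
\begin{equation}\label{factor}
g(s,\cdot)=\prod_a\exp\big(s\,y_a(s,\cdot)\,v_a\big),\qquad v_a\in\{\qi,\qj,\qk\},
\end{equation}
with $y_a$ smooth and real. To see this, divide $[0,s]$ into many equal parts and
use the coordinates $e^{y_1\qi}e^{y_2\qj}e^{y_3\qk}$ near the identity.

\begin{lemma}\label{haar}
There is a smooth map $\pad:[0,1]\times\CC^6\to G$ with $\pad(0,\cdot)=1$, such
that $\xi\mapsto\pad(1,e(\xi))$ sends Lebesgue measure on $\T^6$ to Haar measure.
\end{lemma}

\begin{proof}
We first find a smooth $h:\T^4\to[0,\pi/2]$ with distribution $\sin(2h)\,dh$. The
Morse function $\sum_1^4\cos2\pi u_l$ has one minimum, one maximum, and the
further critical values $-2,0,2$. In a box where a function is a coordinate, one
can create two critical points of indices $j,j+1$ \cite[Lemma 8.2]{Mi}.
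Conjugating by a change of that coordinate gives them any two prescribed
increasing values in its range. Do this in eight disjoint thin boxes running from
level $-3$ to level $3$, for $0\le j\le3$ and for the values $(-2,0)$ and $(0,2)$.
Each of the three interior critical levels now contains points with indices in
all classes modulo $4$.

Take a smooth positive density which, in a Morse chart at each critical point
$o$, is a constant $a_o$. By stationary phase, a point of index $j$ and value $b$
contributes
$$
-\pi^2\xi^{-2}e^{\qi b\xi}\,(-\qi)^ja_o+O(\xi^{-\infty})\qquad(\xi\to+\infty)
$$
to the Fourier transform of the image measure. Choose the $a_o>0$ so that these
terms cancel on each interior level. The image density is then smooth and
positive on $(-4,4)$. Near the ends it is proportional to the distance to the
end. Rescale the interval to $[0,\pi/2]$ and call the function $h$. The quotient
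of $\sin2h$ by the image density is smooth and positive on the closed interval.
Multiply the density on $\T^4$ by this function of $h$. By Moser's theorem
\cite{Mo}, a diffeomorphism carries Lebesgue measure to the resulting probability
density, and composing with it gives the required $h$.

The map $\cos h(u)\,e(\xi_1)+\qj\sin h(u)\,e(\xi_2)$ sends Lebesgue measure to
Haar measure. Shrinking $h$ to $0$ shows that it is null-homotopic. By
\eqref{factor} it is a product of factors $\exp(y_av_a)$. Extend the $y_a$ from
$e(\T^6)$ to $\CC^6$ and put $\pad(s,\cdot)=\prod_a\exp(sy_av_a)$.
\end{proof}

We use one \emph{permanent pad} for each index $c\le20d$, and one \emph{left pad}
and one \emph{right pad} for each factor of $M$. Each pad $\pi$ has a \emph{key}
$\kappa_\pi$, a $6\times d$ matrix with integer entries in $[1,N^{1/3}]$.

\begin{lemma}\label{keys}
The keys can be chosen as follows. Let $\pi$ be a pad, and let $\mu$ be a row of
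$A$ or of a key other than $\kappa_\pi$. Consider a combination, with integer
coefficients $c_i$, of the numbers
$$
1/\epsilon,\quad\alpha_l/\epsilon,\quad\alpha_l,\quad\mu_l\alpha_l\quad(1\le l\le d),
$$
and of the coordinates of the vectors $\kappa\alpha$, for all keys $\kappa$. If
$\prod_i(1+|c_i|)\le N^{d/4}$ and some coordinate of $\kappa_\pi\alpha$ has a
nonzero coefficient, then the combination has modulus at least $2\lambda^{1/2}$.
\end{lemma}

\begin{proof}
Choose the keys at random. There are $N^{d/4+o(1)}$ conditions. Given one of
them, fix everything except a row of $\kappa_\pi$ with nonzero coefficient. By
\eqref{dioph}, two values of this row give combinations which differ by at least
$\mathrm{const}\,N^{(1-d)/3}>4\lambda^{1/2}$. So the condition fails with
probability $O(N^{-d/3})$.
\end{proof}

Number the private factors by integers $k\le6d$, and fix a private type $\tau_0$.
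Let $E:M\to M$ multiply the private factor $k$ on the left by
\begin{equation}\label{perm}
P_k=\prod_{c=1}^{20d}\pad\Big(\sigma_{kc}(\bz_1),\,
e\big(\kappa_c(Bx^c(\bz_1)-w_{\tau_0}\alpha)\big)\Big).
\end{equation}
This is a smooth function of $\bz_1$ and $\bz_2$. By \eqref{lag} it is constant
along $\alpha$ outside $\supp\chi_{\tau_0}$. In a box, $E^\ent$ and $E^\out$ denote
multiplication by the values of the $P_k$ at the entry and at the exit.

\subsection{Words}

Fix a box. A \emph{gate} with \emph{target} $k$ multiplies $\hat z_k$, on the left
or on the right, by a $G$-valued function of $q$, $\hat\theta$ and the other
factors of $\hat z$. The target is never in a clock block of the box, and the
function never depends on spare factors. Gates preserve volume and the functions
$t,q,\hat\theta$.

A \emph{letter} is a gate $\exp f$, where $f$ is $\g$-valued, regular of order
$-3$, and supported over a fixed compact subset of $D$. A \emph{word} is a list of
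$N^{o(1)}$ letters. Its inverse is the reversed list of inverse letters. A
\emph{state} of a word is the composition of an initial segment, with the last
letter $\exp f$ replaced by $\exp(sf)$, $0\le s\le1$. The aim of this subsection
is to write certain highly oscillating gates as words.

\begin{lemma}\label{products}
Let $F$ be a real function on a fixed product $Z_0\times\dots\times Z_p$ of compact
manifolds, regular of order $a\ge0$, and let $v\in\{\qi,\qj,\qk\}$. There are
$L=N^{o(1)}$ functions $f_1,\dots,f_L$ with values in $\g$, regular of order
$a/(p+1)$ and each depending on only one of the $p+1$ variables, such that
$$
\exp(sf_1)\cdots\exp(sf_L)-\exp(s^{p+1}Fv)
$$
is negligible on $[0,1]\times Z_0\times\dots\times Z_p$.
\end{lemma}

\begin{proof}
Let $g=(g_0,\dots,g_p)$ be real variables. Consider finite products of factors
$\exp(cg_lv_1)$, with $c\in\R$ and $v_1\in\{\qi,\qj,\qk\}$. Each basis vector of
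$\g$ is half the bracket of the other two. So for any monomial $Q(g)$ of degree
$r\ge1$ and any basis vector $v_1$, an iterated commutator gives such a product
equal to $\exp(Q(g)v_1)+O(|g|^{r+1})$. Correcting one degree at a time, we get for
every $K$ a product equal to
\begin{equation}\label{comm}
\exp(g_0\cdots g_p\,v)+O(|g|^K).
\end{equation}

Embed each $Z_l$ in a torus and extend $F$. Its Fourier modes beyond $N^\eta$ form
a negligible function for each $\eta>0$, hence also if $\eta\to0$ slowly. So, up to
a negligible function, $F$ is a sum of $N^{o(1)}$ products $g_0\cdots g_p$, where
$g_l$ is a function on $Z_l$ which is regular of order $a/(p+1)$.

Now take a new $\eta>0$. Split each product into $\lceil N^\eta\rceil$ equal ones,
dividing its factors equally, and apply \eqref{comm} to $sg$ for each of them. The
main terms commute. The total error in $C^r$ is at most
$N^{\eta(r+1)-\eta K/(p+1)+o(1)}$. Let $\eta\to0$ and $\eta K\to\infty$ slowly.
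\end{proof}

Choose a set of non-spare factors of $\hat z$, called the \emph{data}. A
\emph{formula} is a finite rooted tree of fixed shape, whose nodes are real
functions of $q$, $\hat\theta$ and the data. A node $y$ is obtained from its
children $y_1,\dots,y_p$ by one of two rules:
\begin{enumerate}[(F1)]
\item $y=F(q,\hat\theta,\text{data},e^{\qi y_1},\dots,e^{\qi y_p})$, with $F$ regular
and bounded, $p\ge0$;
\item $y=\Lambda y_1$, with $y_1$ bounded and $\Lambda$ a constant, $|\Lambda|\le N^3$.
\end{enumerate}
The root is called \emph{computable}. So is a vector whose real coordinates are
computable. A bounded $y$ can be recovered from $e^{\qi cy}$ with $c$ small, so
fixed smooth functions of bounded computable functions are computable.

\begin{lemma}\label{words}
Let $y$ have a formula of height $h$. Let $\psi$ be a fixed smooth function with
compact support in $D$, and $v\in\{\qi,\qj,\qk\}$. Let $r_1,\dots,r_h,k$ be distinct
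factors outside the data and the clock blocks, the \emph{auxiliary} factors $r_a$
not being spare. Then the gate $\exp(\psi yv)$, with target $k$ and on either side,
is the composition of a word supported over any given neighborhood of $\supp\psi$.

A state of this word moves only $r_1,\dots,r_h,k$. It multiplies each of them by a
regular function of $s,q,\hat\theta$, the data, the initial values of the factors
preceding it in this list, and the following quantities, attached to the nodes of
one branch of the formula:
\begin{enumerate}[(i)]
\item for a node {\rm(F1)}, the functions $e^{\qi\tilde\psi y_a}$, where the $y_a$ are
its children and $\tilde\psi(q)$ is fixed;
\item for a node {\rm(F2)}, boundedly many functions $e^{\qi\Lambda g}$, where $g$ is
a fixed smooth function of $s,q,y_1$ and of one preceding auxiliary factor,
determined by the node.
\end{enumerate}
\end{lemma}

\begin{proof}
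We use induction on $h$. A leaf needs one letter. Otherwise write $r$ for the
initial value of the factor $r_h$. Choose cutoffs, supported in the given
neighborhood, with $\psi^+=1$ on $\supp\psi$ and $\tilde\psi=1$ on $\supp\psi^+$.

Suppose that the root is of kind (F1). By induction there are words $\omega_a$
which change $r$ to $r^a=e^{\qi\tilde\psi y_a}r$. On $\supp\psi^+$ we have
$e^{\qi y_a}=r^ar^{-1}$. So $\psi y$ is a regular function of the $p+1$ variables
$(q,\hat\theta,\text{data},r),r^1,\dots,r^p$. Apply lemma \ref{products} with
$s=\psi^+$. To produce a factor which depends on $r^a$, use $\omega_a$, then one
letter with target $k$, then $\omega_a^{-1}$. The resulting word restores the
auxiliary factors exactly. It multiplies $k$ by $\exp(\psi yv)$ up to a negligible
error, and one more letter removes this error.

Suppose that the root is of kind (F2). Let $(\varrho_a)$ be a finite smooth
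partition of unity on $G$ with small supports. Since $e^{\qi\pi}=-1$, there are
smooth functions $h_a$ on $G$ with
$\frac d{d\xi}\big|_0h_a(e^{\qi\xi}r)=\varrho_a(r)-\varrho_a(-r)$. Take a unit
vector $v^\perp\in\g$ orthogonal to $v$. Let $\iota_a(r)=\exp(b_a(r)v^\perp)$, where
$b_a=0$ near $\supp\varrho_a$ and $b_a=\pi/2$ near $-\supp\varrho_a$. Conjugation by
$v^\perp$ reverses $v$. Hence for all small $\phi$, and every real $L$,
\begin{multline*}
\iota_a(r)\exp\Big(\tfrac L2\big(h_a(e^{\qi\phi}r)-h_a(r)\big)v\Big)\iota_a(r)^{-1}\\
=\exp\Big(\tfrac L2\,v\int_0^\phi\big(\varrho_a(e^{\qi\xi}r)+\varrho_a(-e^{\qi\xi}r)\big)d\xi\Big).
\end{multline*}
The product over $a$ is $\exp(L\phi v)$. Take $\phi=c\psi y_1$ and $L=\Lambda/c$,
with $c$ small and fixed. By induction a word changes $r$ to $e^{\qi\phi}r$. Each
left side is produced by this word, its inverse, and four letters with target $k$.
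We multiply the exponents of these four letters by $\psi^+$. Where $\psi^+\ne1$ we
have $\phi=0$ and they cancel.

In both cases the auxiliary factors are, at each moment, at rest or in a state of
the word for a single child. The description of the states follows by induction.
\end{proof}

Here are the formulas we need. Using two branches of the argument, choose fixed
smooth functions such that
$$
w^{[k]}=\varrho_1(w)e^{\qi kg_1(w)}+\varrho_2(w)e^{\qi kg_2(w)}
$$
equals $(w/|w|)^k$ for all $k\in\Z$ and $1\le|w|\le\max_{c,G}|\ell_c|$. If $w$ is
bounded and computable and $|k|\le N^3$, then $w^{[k]}$ is computable. So are
\begin{equation}\label{chars}
e(\mu\cdot\hat\theta)=\prod_le(\hat\theta_l)^{[\mu_l]}\qquad\text{and}\qquad
\prod_l\ell_c(\hat z_l)^{[k_l]} .
\end{equation}
The second product, taken over a block, equals $e(k\cdot x^c(\hat\bz))$ where
$|\hat\bz|_c\ge1$. In the first, $\mu$ will always be a row of $A$ or of a key. We
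call its real and imaginary parts \emph{character nodes}.

By \eqref{static} and \eqref{chars}, the values at the entry or exit of the clocks
of levels $n$ and $n+1$ are computable. So are those of $e(B'x^c(\bz))$, where
$|\bz|_c\ge1$. The values of the $P_k$ are fixed smooth functions of $\hat\bz_1$, of
the quantities \eqref{chars}, and of the functions
$e(w_{\tau_0}\kappa_c\alpha)$, which are obtained from the clocks by (F2). All these
formulas have height at most $C$, because a node may have many children.

\subsection{The vector fields}

To \emph{schedule} a letter $\exp f$ in an interval of values of $t$, its
\emph{slot}, we choose a smooth function $\beta(t)$ which passes from $0$ to $1$ in
that interval. We then add to $\alpha$ the vector field which moves the target, on
the appropriate side, with velocity $\epsilon\dot\beta(t)f$. This field has zero
divergence. If letters are scheduled in successive slots, the flow from the entry
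to time $t$ acts on $\hat z$ by a state of their list.

Fix a box of type $\tau$. Let $D_0\Subset D$ be the projection of the part of
$\supp\chi_\tau$ in this box. Fix cutoffs $\psi_1,\dots,\psi_7$ on $D$, each equal to
$1$ near the support of the next, with $\psi_7=1$ near $D_0$. For $i\ge2$, words for
gates involving $\psi_i$ are taken with support in the interior of
$\{\psi_{i-1}=1\}$. The \emph{working pad} of a factor is its pad on the side
opposite to that of the type. To \emph{put on} a left or right pad with cutoff
$\psi$ is to multiply on that side by $\pad(\psi,e(\kappa_\pi\hat\theta))$. To
\emph{take off} a pad with cutoff $\psi$ is to apply the gate which multiplies its
first argument by $1-\psi$.

\subsubsection*{The opening}
The word $O^\ent$ performs the following steps.
\begin{enumerate}[1.]
\item Put on the right pads of the private factors, with cutoff $\psi_1$.
\item Take off the permanent pads \eqref{perm}, evaluated at the entry, with cutoff
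$\psi_2$.
\item For a right type only, put on the left pads of the private factors, with
cutoff $\psi_3$.
\item For a right type only, take off their right pads, with cutoff $\psi_4$.
\item If $\tau$ is public, put on its working pad, with cutoff $\psi_5$.
\end{enumerate}
Each step is a word by \eqref{factor} and lemma \ref{words}. The only data are
$\hat\bz_1,\hat\bz_2$, in step 2. We take the auxiliary factors in a block $\bz_4$ or
$\bz_5$ which does not contain $\tau$. Define $O^\out$ in the same way, with the
values at the exit. Let $E^*$ put on the working pads of $\tau$ and of all private
factors, with cutoff $1$. Then, as maps,
\begin{equation}\label{open}
\begin{gathered}
O^\ent E^\ent=O^\out E^\out=E^*\quad\text{where }\psi_5=1,\\
E^\ent=E^\out\ \text{ and }\ O^\ent=O^\out\quad\text{for }q\notin D_0 .
\end{gathered}
\end{equation}

\subsubsection*{The menu}
Consider the following quantities attached to a point of the box:
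\begin{enumerate}[(V1)]
\item the non-spare private factors of $\hat z$ other than $\tau$;
\item for each box of level $n+1$ whose clock blocks do not contain $\tau$, the
values at the entry of its two clocks, of $e(B'x')$, and of $e(\nu'(t'))$.
\end{enumerate}
Here $x',t'$ are the functions $x,t$ of that box, and
$$
\nu_n(t)=N_{n-1}^{\,\beta_0(t)},
$$
where $\beta_0$ is a fixed nondecreasing smooth function passing from $0$ to $1$
inside $(\frac13,\frac23)$. The last two quantities in (V2) are needed only when
the entry point lies in that box. Elsewhere we accept whatever their formulas give.

Note that $\nu'/N$ is regular and bounded. So all these quantities are computable
from $\hat z$, and therefore also from $E^*\hat z$, by formulas which begin by
dividing by the working pads. Split their real coordinates into groups of at most
$d$, each using data from at most two private blocks. We need at most $C$ groups
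for (V1), and at most $C$ for each box in (V2).

For each group choose two private blocks containing neither its data nor $\tau$.
The first is its \emph{register}. The second supplies the auxiliary factors. The
\emph{view} of the group $(y_1,y_2,\dots)$ is the word, given by lemma \ref{words},
which multiplies the $l$-th factor of the register by $e^{\qi\psi_6y_l}$. Where
$\psi_6=1$, the $y_l$ are fixed smooth functions of the values of the register
before and after the view. We count the empty word as a view. The \emph{menu} is
the concatenation, over all views $\omega$, of
$$
\omega,\quad\text{an empty slot},\quad\omega^{-1}.
$$

\subsubsection*{Letters of depth zero}
Schedule $O^\ent$ in $(\frac18,\frac14)$ and $(O^\out)^{-1}$ in $(\frac34,\frac78)$.
Use slots of equal length, surrounded by gaps of that length, and rescalings of one
step function. Lay out the menu in the same way on $[0,1]$, with step functions
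$\beta_a$. Then run it $N_{n-1}-1$ times in the middle third of the box, using the
step functions $\beta_a(\nu(t)-i)$ in the $i$-th run. All these letters have
\emph{depth} $0$. Consecutive slots are at distance at least $N_{n-1}^{-2}$.

The reason for this choice of $\nu$ is the following. The runs together are
described by a regular function of $e(\nu)$. At the same time, each of the first
$N^{o(1)}$ runs can be addressed by itself: for $i\le N^{o(1)}$ the function
$\beta_a(\nu(t)-i)$ is regular, because $|\nu^{(s)}|=O(\nu\log^sN)$.

\subsubsection*{Letters of higher depth}
We define by induction on $j\ge1$, simultaneously for all large $n$, a list of
$N^{o(1)}$ letters of depth $j$ in each box. They have the target and side of the
type and are regular of order $j$. Each belongs to a view. The letters of depths
$1,2,\dots$ are scheduled in this order, one in each run of the menu, in the empty
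slot of their view.

With this scheduling, the letters of depth $j\ge0$ with a given box, target and
side add up to a velocity
\begin{equation}\label{form}
\epsilon\,F^j\big(t,e(\nu(t)),q,\hat\theta,\hat z\big),
\end{equation}
where $F^j$ is regular of order $j$ for $j\ge1$, and of order $-4$ for $j=0$.

Suppose that depth $j$ is defined. Take our box of type $\tau$, and a box of level
$n+1$ as in (V2). Let $F'$ be the function $F^j$ of the latter, for the target and
side $\tau$. Put
\begin{equation}\label{Phi}
\begin{gathered}
\Phi=\lambda\int_0^1\chi_\tau(\varphi_sq)\,
F'\big(t'_s,e(\nu'(t'_s)),q',\hat\theta',\hat z'\big)\,ds,\\
t'_s=t'+\lambda\big(s-w_\tau(\varphi_sq)\big).
\end{gathered}
\end{equation}
The primed coordinates are evaluated at the entry of our box, and $\Phi=0$ if that
point is outside the box of level $n+1$. For a right type we conjugate $\Phi$ by
the coordinate of $e(x-x')$ acting on $\tau$, if there is one. This converts right
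multiplication of $\hat z'_\tau$ into right multiplication of $\hat z_\tau$.

Now $F'$ is supported in a fixed compact part of its box, $x-x'$ is a fixed smooth
function of $\hat z$, and $\nu'(t'_s)-\nu'(t')$ is a regular function of $(s,q,t')$.
Therefore $\Phi$ is a regular function of $q$, of the public factors of $\hat z$
other than $\tau$, and of (V1) and (V2). Its order is at least
$$
R(j-4)+d-1\ \ge\ R(j+1).
$$
Express $\Phi$ in terms of $E^*\hat z$. It becomes a regular function, of the same
order, of at most $C\le R$ variables. One of them consists of $q$ and the non-spare
factors other than $\tau$, at rest. The others are the values of the registers in
the relevant views.

Write $\exp\Phi=e^{\Phi_1\qi}e^{\Phi_2\qj}e^{\Phi_3\qk}$ and apply lemma
\ref{products} to each factor, with $s=\psi_7$. Remove the negligible error by one
more letter, belonging to the empty view. Do this for every box in (V2). We obtain
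$N^{o(1)}$ letters, regular of order $j+1$, and these are the letters of depth
$j+1$. The working pad of $\tau$ is on the opposite side, so it commutes with them.
Thus the letters coming from $\Phi$, each executed in its view, compose exactly to
\begin{equation}\label{effect}
E^*\circ\exp\Phi\circ(E^*)^{-1}.
\end{equation}

Finally let $j(n)$ be nondecreasing and tend to infinity slowly. Define $X_n$ by
scheduling all letters of depth at most $j(n)$ in all boxes of level $n$. Define
$\widetilde X_n$ likewise, with depths at most $j(n+1)+1$. If the growth is slow
enough, the letters of positive depth used in either field are $N^{o(1)}$ in number,
and the estimates above hold uniformly for them. Since their orders tend to
infinity with the depth, we may also assume that
\begin{equation}\label{tail}
\widetilde X_n-X_n\quad\text{is negligible.}
\end{equation}

\subsection{The conjugacies}

\begin{lemma}\label{conjugacy}
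There is a volume preserving diffeomorphism $H=H_n$ of frequency $N^{C}$ such that
$H_*X_{n+1}=\widetilde X_n$.
\end{lemma}

\begin{proof}
We first move the action of the letters of level $n+1$ into the boxes of level $n$.
Let $\exp f$ be one of them, with target and side $\tau$ and step function $\beta$.
In its box consider the map which multiplies $\hat z'_\tau$, on that side, by
\begin{equation}\label{sync}
\exp\big((\beta(t'-\lambda w_\tau)-\beta(t'))f\big).
\end{equation}
Here $w_\tau$ is a function of two clocks of level $n$, and does not depend on the
factor $\tau$. The map preserves volume and $t',q'$. It is supported within
$O(\lambda)$ of the slot, while slots of level $n+1$ are $N^{-2}$ apart. So these
maps have disjoint supports, and together they define a diffeomorphism $S$. By
\eqref{lag}, the derivative of $t'-\lambda w_\tau$ along the flow is
$\epsilon'\chi_\tau$. Hence in $S_*X_{n+1}$ the velocity of our letter has become
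$$
\epsilon'\,\chi_\tau\,\dot\beta(t'-\lambda w_\tau)\,f .
$$
Thus $S_*X_{n+1}=\alpha$ outside the boxes of level $n$. In a box of type $\tau$, its
flow from the entry to time $t$ acts on $\hat z$ by a gate $\Gamma_t$ with target
$\tau$. We have $\Gamma_t=\mathrm{id}$ if $t\le\frac13$ or $q\notin D_0$, and
$\Gamma_t=\Gamma_1$ if $t\ge\frac23$. During one crossing $t'$ changes by $\lambda$,
so at most one letter acts. Hence $\Gamma_1$ is the product of the gates $\exp\Phi$
of \eqref{Phi}, in any order. The same formula with $\int_0^t$ gives $\Gamma_t$.

Let $W_t$ be the action on $\hat z$ of the flow of $\widetilde X_n$ from the entry to
time $t$. By \eqref{effect} and \eqref{open},
$$
W_1=(O^\out)^{-1}E^*\,\Gamma_1\,(E^*)^{-1}O^\ent=E^\out\,\Gamma_1\,(E^\ent)^{-1}.
$$
Define
\begin{equation}\label{Hdef}
\widetilde H=W_t\,E^\ent\,\Gamma_t^{-1}\ \text{ in the boxes},\qquad
\widetilde H=E\ \text{ elsewhere},\qquad H=\widetilde H\circ S .
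\end{equation}
By the formula for $W_1$, the two definitions of $\widetilde H$ agree near the
boundary of each box. So $\widetilde H$ is a volume preserving diffeomorphism. It
sends $S_*X_{n+1}$ to $\widetilde X_n$: in the boxes by construction, and elsewhere
because the $P_k$ are constant along $\alpha$ there.

The clocks, $\hat\theta$ and $e(\nu)$, of both levels, have frequency $N^C$. By
\eqref{form}, $S$ and $\Gamma_t$ are given by regular functions of these and of the
coordinates $\hat z,\hat z'$. In $W_t$, every completed gate of the opening has a
computable value, and every completed view has been undone or has a computable
value. The letters of positive depth contribute a product of $N^{o(1)}$ regular
functions of the registers and of the variables at rest. The one unfinished word is
described by lemma \ref{words}. All formulas have height at most $C$, so the
quantities listed in that lemma have frequency $N^C$. The bound for $H$ follows.
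\end{proof}

Fix an absolute constant $C_1\ge1$ such that $H$, and the clocks composed with $S$,
have frequency $N^{C_1}$. Put
$$
J=J_n=N_{n-1}^{4C_1}=N^{4C_1/R}.
$$

\subsection{Averaging}

To treat the time-one map as well, we work on $M\times\T$. The extra coordinate is
$\vartheta$, we write $\partial=\partial/\partial\vartheta$, and all our
diffeomorphisms fix $\vartheta$. Expand functions in Fourier modes for the action of
$\T^d\times\T$. The \emph{speed} of the mode $(k,k_0)$ is $|k\cdot\alpha+k_0|$. A
moderate sequence is \emph{fast} if the sum of its modes of speed less than
$\epsilon\lambda^{1/2}$ is negligible.

\begin{lemma}\label{solve}
If $g$ is fast and has frequency $N^{4C_1}$, there is a moderate $u$ such that
$(X_{n+1}+\partial)u-g$ is negligible.
\end{lemma}

\begin{proof}
By \eqref{form}, $X_{n+1}-\alpha$ is $\epsilon\lambda N^{5R}$ times a vector field of
frequency $N^C$. Along an orbit $x\mapsto z\cdot x$, its components in an invariant
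frame are functions of $B'x$, with the same bounds. So it differs by a negligible
field from the sum $V$ of its modes of speed at most $\epsilon\lambda^{3/4}$.

Let $g_0$ be the sum of the modes of $g$ of speed at least $\epsilon\lambda^{1/2}$. Put
$$
u_i=(\alpha+\partial)^{-1}g_i,\qquad g_{i+1}=-Vu_i .
$$
For fixed $i$ and large $n$, all modes of $g_i$ have speed at least
$\frac12\epsilon\lambda^{1/2}$. The torus acts by isometries, so
$\|u_i\|_{H^s}\le\epsilon^{-1}\lambda^{-1/2}\|g_i\|_{H^s}$. By induction
$$
\|g_i\|_{H^s}=O\big((\lambda^{1/2}N^{5R+C})^iN^{Cs}\big)=O(N^{Cs-i}).
$$
Since $(\alpha+\partial+V)(u_0+\dots+u_{i-1})=g_0-g_i$, it remains to let
$i\to\infty$ slowly.
\end{proof}

\begin{lemma}\label{hide}
Let $f$ be a function on $M\times\T$ of frequency $J$.
\begin{enumerate}[(a)]
\item If the average of $f$ over the private half vanishes identically, then
$f\circ H$ is fast.
\item If the average of $f$ over $M$ vanishes identically, there is a function $g$ of
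frequency $N^{4C_1}$, whose average over the public half vanishes identically, such
that $f\circ H-g$ is fast.
\end{enumerate}
\end{lemma}

\begin{proof}
Only polynomially many modes of a moderate function matter. So for (a) it is enough
to show, uniformly in $z$, that the Fourier coefficients of
$(x,\vartheta)\mapsto f(H(z\cdot x),\vartheta)$ of speed less than
$\epsilon\lambda^{1/2}$ are $O(N^{-a})$ for all $a$. Fix $z$. In this proof $x$ is the
variable on this orbit, and $\theta=Bx$.

\emph{Step 1: background functions.} Call a function of $x$ \emph{background} if it
is a function of frequency $N^C$ of the variables
$(A\theta,\theta_1,\theta_2,\theta_3)\in\T^{d+3}$. By \eqref{sync} and \eqref{form},
$$
S(z\cdot x)=b\cdot x,
$$
where $b$ is an $M$-valued background function, at distance $o(1)$ from $z$. From now
on all functions on $M$ are evaluated at $S(z\cdot x)$. Substituting $b\cdot x$ in
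their definitions, we see that the following are background wherever they are used:
the clocks of both levels, the functions $t,q,\hat z,\Gamma_t^{-1}\hat z$, and the
functions
$$
x^c(\bz)-x,\qquad\hat\theta-\theta,\qquad A\hat\theta .
$$
The formulas of the opening are evaluated on the background data
$\hat\bz_1,\hat\bz_2$. Those of the views are evaluated on $E^*\Gamma_t^{-1}\hat z$,
and begin by recovering $\Gamma_t^{-1}\hat z$. It follows that every node, other than
a root, is either background (up to the factor $\Lambda$) or lies in the subtree of a
character node. In such a subtree, the children of the character node come from the
functions $e(\mu_l\hat\theta_l)$, and each node below them depends on a single
$\hat\theta_l$.

\emph{Step 2: the shape of $H$.} Take a partition of unity by $N^C$ background
functions, which are functions of the three clocks. We arrange that each piece lies
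either in the region where $\widetilde H=E$, or in a box. In the latter case it meets
at most one slot and lies over a fixed small subset of $D$.

We claim that on each piece the factors of $M$ can be ordered, with a final segment
$\mathcal H$ containing all private factors, so that the following holds. For each
$k\in\mathcal H$ there is a pad $\pi(k)$ such that the coordinate $k$ of
$H(z\cdot x)$ is
\begin{equation}\label{shape}
g_k\ \pad\big(1,e(\kappa_{\pi(k)}\theta+b_k)\big)\ \tilde g_k ,
\end{equation}
with $b_k$ background. Moreover $g_k$, $\tilde g_k$ and all coordinates preceding $k$
are regular functions of boundedly many background functions and of
\begin{enumerate}[(i)]
\item the characters $x_l$, $\theta_l$, and $\kappa_\pi\theta$ for $\pi\ne\pi(k)$;
\item the characters $\mu_l\theta_l$, $1\le l\le d$, for one row $\mu$ of $A$ or of a key
other than $\kappa_{\pi(k)}$;
\item boundedly many functions of frequency $N^C$ of the background variables and of
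at most $C$, in all, of the characters in (i).
\end{enumerate}

Completed gates contribute only background functions and characters of kind (i). By
step 1 and lemma \ref{words}, the unfinished word contributes in addition (ii) and
(iii). Indeed, a branch has at most $C$ nodes and passes through at most one
character node, and an auxiliary factor at rest is a background function times at
most one pad. It remains to choose the order and $\pi(k)$. We need $\pi(k)$ to be on
the factor $k$ with first argument $1$, and its key to be used by nothing else that
affects $k$ or a preceding factor. There are three cases, and we take the pieces so
small that each falls under one of them. Let $D_1\supset D_0$ be a fixed compact
subset of the interior of $\{\psi_5=1\}$, over which the menu and the letters of
positive depth are supported.

\emph{Where $\widetilde H=E$.} Put the public factors first, and let $\pi(k)$ be the
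permanent pad $c(k)$ of \eqref{greedy}. One choice of $c(k)$ serves for the whole
orbit, by compactness, because $b$ is close to $z$.

\emph{In a box, outside $[\frac13,\frac23]\times D_1$.} By \eqref{Hdef},
$\widetilde H$ is $E^\ent$ followed by a state of $O^\ent$, or $E^\out$ followed by a
state of $O^\out$. All the multipliers are functions of the public half. Put the
public factors first. Consider the last step of the opening which has begun and whose
support meets the piece. If there is none, or if it is step 1, take $\pi(k)=c(k)$.
For steps 2 and 3 take the right pad of $k$, for step 4 its left pad, and for step 5
its working pad. Since the cutoffs are nested, this pad has first argument $1$. The
step in question does not use its key.

\emph{In a box, where $\frac14<t<\frac34$ and $\psi_5=1$.} Here $\widetilde H$ is
$E^*\Gamma_t^{-1}$, followed by part of the runs of the menu. Let $\mathcal H$ consist
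of the private factors and $\tau$, and let $\pi(k)$ be the working pad. Apart from
$\tau$, only the auxiliary factors and the register of the current view are displaced
by the runs. Order the factors as follows: the public ones other than $\tau$, the
private ones at rest, the auxiliary ones in their order, the register, and $\tau$.
The current view uses only the keys of its data, which are at rest and come earlier.
The factor $\tau$ has been multiplied by a regular function of $q$, $\hat\theta$, the
step function of the current slot, the other factors at rest, and the background
quantities (V1), (V2). None of these involves its own pad. This proves the claim.

\emph{Step 3: Fourier expansion.} Let $f$ have frequency $J$ and zero average over the
factors in $\mathcal H$. Averaging successively from the last factor, write
$f=\sum_{k\in\mathcal H}f_k$, where $f_k$ does not depend on the factors after $k$ and
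has zero average in the factor $k$.

By the claim, the product of $f_k\circ H$ with the cutoff of the piece is obtained
from a function on a torus by substituting characters for its variables. These are
the background variables, the characters (i) and (ii), the six characters
$\kappa_{\pi(k)}\theta$, and $\vartheta$. By \eqref{shape} and lemma \ref{haar}, this
function has zero average in those six variables. A derivative costs at most $N^C$ in
the background variables and in $C$ of the others. It costs at most $JN^{o(1)}$ in the
remaining ones, of which there are at most $Cd$. Up to a negligible error we may
therefore keep only Fourier indices bounded by $N^C$ and $J^2$ respectively.

Consider one remaining term. The variables $A\theta$ contribute
$O(\epsilon\lambda N^C)$ to its speed. The others contribute $\epsilon$ times a
combination as in lemma \ref{keys}, with
$$
\prod_i(1+|c_i|)\le N^C(2J^2)^{Cd}\le N^{C+Cd/R+o(1)}\le N^{d/4},
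$$
in which $\kappa_{\pi(k)}\alpha$ does occur. So its speed is at least
$\epsilon\lambda^{1/2}$. Summing over $k$ and the pieces proves (a).

\emph{Step 4: proof of} (b). Let $\bar f$ be the average of $f$ over the private half.
By (a), $(f-\bar f)\circ H$ is fast. For each box whose type $\tau$ is public, let
$\bar f_\tau$ be the average of $\bar f$ over $\tau$. Take a fixed cutoff $\eta(t,q)$,
equal to $1$ on $[\frac13,\frac23]\times D_1$ and supported in the third region of
step 2. Step 3 shows that $(\eta\circ S)\cdot(\bar f-\bar f_\tau)\circ H$ is fast.
Hence $f\circ H-\tilde g\circ S$ is fast, where
$$
\tilde g=\bar f\circ\widetilde H-\sum\eta\cdot(\bar f-\bar f_\tau)\circ\widetilde H
$$
and the sum is over these boxes.

The public coordinates of $\widetilde H$ depend only on the public half, with one
exception: the coordinate $\tau$ over $[\frac13,\frac23]\times D_1$. There $\eta=1$. So
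$\tilde g$ does not depend on the private half.

Now fix the private half. It contains the clocks of level $n+1$, so it determines which
map \eqref{sync}, if any, acts. On the public half this map is either the identity or
a multiplication of one factor by a function of the others. In both cases it
preserves volume. Therefore the average of $\tilde g\circ S$ over the public half is a
function $c(\vartheta)$ alone. As $f\circ H$ has zero average over $M$, the function
$-c$ is the average over $M$ of a fast function, and so it is fast. Take
$g=\tilde g\circ S-c$.
\end{proof}

\subsection{End of the proof}

Fix a large $n_0$ and put $\mathbf H_n=H_{n_0}\circ\dots\circ H_n$. For a function $f$
and $s\ge1$, the chain rule gives constants $K_s$ with
\begin{equation}\label{compose}
\|f\circ\mathbf H_n\|_s\le K_s^{\,n}(N_{n_0}\cdots N_n)^{C_1s}\|f\|_s
=O(N_n^{3C_1s})\,\|f\|_s .
\end{equation}
So $\mathbf H_n$ and its inverse are moderate. By lemma \ref{conjugacy} and
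\eqref{tail},
$$
(\mathbf H_n)_*X_{n+1}-(\mathbf H_{n-1})_*X_n=(\mathbf H_{n-1})_*(\widetilde X_n-X_n)
$$
is negligible. Hence $(\mathbf H_n)_*X_{n+1}$ converges in $C^\infty$ to a vector field
$X$ which preserves Haar measure, and $X-(\mathbf H_n)_*X_{n+1}$ is negligible.

We check the hypothesis of proposition \ref{criterion} for $X+\partial$ on
$M\times\T$. Let $(f_n)$ be moderate with zero average. Its average over $M$ is a
function of $\vartheta$, which is dealt with by integration. So suppose that this
average vanishes. After dividing by a power of $N_n$ and shifting the index by a
constant, we may suppose that $f_n$ has frequency $N_{n-1}^{C_1}$. By \eqref{compose},
$f_n\circ\mathbf H_{n-1}$ has frequency $J_n$. Lemma \ref{hide}(b) gives
$$
f_n\circ\mathbf H_n=(\text{a fast function})+g_n ,
$$
where both terms have frequency $N_n^{4C_1}=J_{n+1}$. The function $g_n$ has zero
average over the public half of level $n$, which is the private half of level $n+1$.
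By lemma \ref{hide}(a), $g_n\circ H_{n+1}$ is fast at level $n+1$. Lemma \ref{solve},
at levels $n$ and $n+1$, now gives moderate $u_n$ and $v_n$ such that
$$
(X_{n+1}+\partial)u_n-(f_n\circ\mathbf H_n-g_n)\quad\text{and}\quad
(X_{n+2}+\partial)v_n-g_n\circ H_{n+1}
$$
are negligible. The sequence $u_n\circ\mathbf H_n^{-1}+v_n\circ\mathbf H_{n+1}^{-1}$ is
moderate, and $X+\partial$ sends it to $f_n$ up to a negligible error. So $X+\partial$
is cohomology free.

Let $f$ be a smooth function on $M$ with zero average, and let $\phi_t$ be the flow of
$X$. Solving $(X+\partial)U=f$ and averaging over $\vartheta$ gives a smooth solution of
$Xu=f$. Next let $b$ be a smooth function supported in $(0,1)$ with integral $1$, and
solve $(X+\partial)U=b(\vartheta)\,f\circ\phi_{-\vartheta}$. Then $u=U(\cdot,0)$
satisfies $u\circ\phi_1-u=f$. This proves theorem \ref{main}.\qed

\begin{proof}[Proof of corollary \ref{coro}]
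The first statement is immediate. Since the flow is minimal, a continuous eigenfunction
has constant modulus. As $M$ is simply connected, its argument lifts to a bounded real
function, which grows linearly along orbits. So the eigenvalue is zero and the
eigenfunction is constant. A minimal flow without nonconstant continuous eigenfunctions
is topologically weakly mixing \cite{KR}.

For the last statement take $m$ not divisible by $10$, so that there is a spare factor.
No multiplier in the construction depends on it. Hence all $X_n$ and $H_n$ commute with
the change of sign of that factor, and $X$ descends to $(S^3)^{m-1}\times SO(3)$.
Averaging solutions over the change of sign shows that the quotient is cohomology free.
Here $\beta_1=0$, so the fiber is the whole manifold, whose fundamental group is $\Z/2$.
\end{proof}

\section{Final remarks and open questions}

We have not tried to estimate the least $m$ for which the proof works. A large
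dimension enters through the inequality $d\ge CR$: a character of size $N$ can have
speed as small as $N^{1-d}$, and this gain in time pays for all the polynomial losses.

\begin{question}
What is the least dimension in which conjecture \ref{conj} fails? Is there a cohomology
free diffeomorphism of $S^3$?
\end{question}

The other ingredient is that $S^3$ carries two commuting transitive actions, so that one
side can be padded while the other is moved. We do not know how to replace this on a
general manifold.

\begin{question}
Does any sphere of dimension at least five carry a cohomology free vector field?
\end{question}

\begin{question}
If a closed manifold carries a cohomology free vector field, is its fundamental group
virtually abelian?
\end{question}

Finally, our examples have no continuous eigenfunctions, but we have not excluded
measurable ones.

\begin{problem}
Decide whether a cohomology free flow can be mixing with respect to its invariant volume.
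\end{problem}

\end{document}
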